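\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\h}{\mathfrak h}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\gA}{\mathfrak A}
\newcommand{\gT}{\mathfrak T}
\newcommand{\gt}{\mathfrak t}
\newcommand{\gq}{\mathfrak q}
\newcommand{\bn}{\mathbf n}
\newcommand{\bF}{\mathbf F}
\newcommand{\sX}{\mathsf X}
\newcommand{\sY}{\mathsf Y}
\newcommand{\1}{\mathbf 1}
\newcommand{\dG}{\mathrm d\Gamma}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Ran}{\operatorname{Ran}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\sm}[1]{[\![#1]\!]}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
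\newtheorem{lem}[prop]{Lemma}
\newtheorem{hypo}[prop]{Hypothesis}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{rema}[prop]{Remark}

\begin{document}

\title{Asymptotic Completeness and Decay of the $Z^0$ Boson in Infinite Volume}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We remove the spatial cutoff from a Hamiltonian model, with ultraviolet cutoff, of the weak decay of the $Z^0$ boson into electrons and positrons. Below any given energy up to which the cutoff allows the boson to decay, and at small coupling, we prove that the mass-renormalized theory is asymptotically complete, with electrons and positrons as its only asymptotic particles. Vacuum polarization is kept, thresholds are included, and the energy may suffice to create any prescribed number of bosons. We also prove the exponential decay law, uniformly in time.
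\end{abstract}

\section{Introduction}

This paper is about the instability of the $Z^0$ boson in the model introduced by Barbaroux, Faupin and Guillot \cite{BFG}. They showed that, at weak coupling, the essential spectrum below the boson mass is purely absolutely continuous. Their work belongs to a programme on the spectral and scattering theory of weak decays, see \cite{BG,BFG2}. For the related model of the bosons $W^\pm$, Alvarez and Faupin \cite{AF} proved asymptotic completeness, building on \cite{DG}.

In all these works the interaction is confined to a bounded region of space. A boson that leaves this region lives forever. Accordingly, the bosons are among the asymptotic particles in \cite{AF}. In a translation invariant theory one expects the opposite: the boson should disappear from the spectrum, and the scattering states of its decay products should span the Hilbert space. Veltman \cite{Ve} explained in resummed perturbation theory why the $S$-matrix should then be unitary on the stable particles alone.

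Asymptotic completeness in translation invariant field theories is known in few cases. These include the two- and three-particle regions of weakly coupled $P(\varphi)_2$ models \cite{SZ,CD}, integrable models \cite{Le}, and models of one electron without pair creation \cite{FGS,GMR}. For gapped lattice systems, scattering states are constructed in \cite{Ya,BDN}, without completeness. We know of no completeness theorem for an infinite-volume field theory with vacuum polarization and an unstable particle. Small-coupling arguments of the type of \cite{Kato,IO} cannot apply directly, since they yield unitary equivalence with the free theory, in which the boson is stable.

We construct the infinite-volume limit of the model and prove that, below a given energy $M$ and at small coupling, its Hamiltonian is unitarily equivalent through the wave operators to that of the free Dirac field \emph{alone}. The energy $M$ may be any multiple of the boson mass, provided the ultraviolet cutoff lies above it. We also show that the bosons disappear in a time of order $g^{-2}$, where $g$ is the coupling constant.

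The model is described in Section \ref{S2}, and the results are stated in Section \ref{S3}.

\section{Description of the model}\label{S2}

\subsection{The Fock space}

We use plane waves. Let $\h_D=L^2(\R^3;\C^4)$ be the one-particle space of electrons and positrons, $\h_Z=L^2(\R^3;\C^3)$ that of the boson, and
\[
\h=\h_D\oplus\h_Z,\qquad \cH=\mathfrak F_a(\h_D)\otimes\mathfrak F_s(\h_Z).
\]
We denote by $\Omega$ the vacuum, by $\iota:\h\to\cH$ the embedding onto the one-particle states, by $P$ the total momentum, and by $N=N_D+N_Z$ the number operator. The annihilation operators are $b_+(\xi_1)$ for electrons, $b_-(\xi_2)$ for positrons and $a(\xi_3)$ for bosons, with $\xi_l=(p_l,s_l)$ for $l=1,2$ and $\xi_3=(k,\lambda)$. Together they form an operator $c=(b,a)$ from $\cH$ to $\h\otimes\cH$. Thus $\|a\psi\|=\|N_Z^{1/2}\psi\|$. All commutators are graded.

The quasi-local algebra $\gA$ is the norm closure of the union, over bounded sets $B\subset\R^3$, of the algebras of bounded operators on the Fock space over $\1_B(x)\h$. It acts irreducibly on $\cH$.

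\subsection{The Hamiltonian}

\subsubsection{The free Hamiltonian}

The masses satisfy $0<2m<m_Z$. We set
\[
\omega(p)=(p^2+m^2)^{1/2},\quad \omega_3(k)=(k^2+m_Z^2)^{1/2},\quad h=\omega\oplus\omega_3,\quad H_0=\dG(h).
\]
Fix an ultraviolet parameter $\Lambda>0$. The interaction will involve only momenta smaller than $3\Lambda$. Hence the modes with $|p|>\Lambda_1:=4\Lambda+m_Z+1$ form a free tensor factor, whose excitations lie above all energies considered here. As part of the ultraviolet cutoff, we modify $\omega$ and $\omega_3$ on these modes only, so that they are smooth, nondecreasing in $|p|$, and constant for large $|p|$.

For $l=1,2,3$, let $0\le\chi_l\le1$ be a smooth function of the momentum, equal to $1$ for $|p|\le l\Lambda$ and to $0$ for $|p|\ge(l+1)\Lambda$. A one-particle state is called \emph{soft} if it is supported in $|p|\le2\Lambda$.

\subsubsection{The interaction}

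The formal interaction is $\int\overline\Psi_e\gamma^\mu(g_V'-\gamma_5)\Psi_eZ_\mu\dd x$. For $f\in C_0^\infty(\R^3;[0,1])$ put $\hat f(p)=(2\pi)^{-3}\int f(x)e^{-ipx}\dd x$ and
\begin{align*}
H_I(f)=\int\Big[&\hat f(p_1+p_2-k)F^{(1)}b_+^*(\xi_1)b_-^*(\xi_2)a(\xi_3)\\
&+\hat f(p_1+p_2+k)F^{(2)}b_+^*(\xi_1)b_-^*(\xi_2)a^*(\xi_3)\\
&+\sum_\pm\hat f(p_1-p_2-k)F^{(3)}_\pm b_\pm^*(\xi_1)b_\pm(\xi_2)a(\xi_3)\Big]\dd\xi_1\dd\xi_2\dd\xi_3+\mathrm{h.c.}
\end{align*}
The kernels are functions of $(\xi_1,\xi_2,\xi_3)$. The first two terms are those kept in \cite{BFG}. The second one polarizes the vacuum. The physical kernels are discussed in Appendix \ref{appA}. The notation $f\to1$ means locally uniform convergence.

At $f=1$ the first term is described by the operator
\[
(\bF\zeta)(\xi_1,\xi_2)=\sum_\lambda F^{(1)}(\xi_1,\xi_2,(p_1+p_2,\lambda))\,\zeta(p_1+p_2,\lambda),\qquad\zeta\in\h_Z .
\]
We define $V=V_++V_+^*$ by $\la\psi',V_+\psi\ra=\la b_-b_+\psi',\bF a\psi\ra$.

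\subsubsection{The total Hamiltonian}

Let $\cM$ be the Banach algebra of matrix valued Fourier multipliers $\mu(p)$ whose convolution kernel is a measure $\check\mu$ with
\[
\|\mu\|_\cM=\int\la x\ra^r\dd|\check\mu|(x)<\infty .
\]
Here and below $r=10$. A \emph{mass counterterm} is a Hermitian element $\delta\in\cM$ acting on $\h_D$ and supported in $|p|\le3\Lambda$. It is allowed to depend on the momentum because the cutoff is not Lorentz invariant.

\begin{defi}
The spatially cut-off Hamiltonian is $H_f=H_0+\dG(\delta)+gH_I(f)$, with $g\in\R$ and $\|\delta\|_\cM\le m/4$.
\end{defi}

Under Hypothesis \ref{hyp1} below, $H_I(f)(N+1)^{-1/2}$ is bounded. So $H_f$ is self-adjoint on $\mathfrak D(N)$.

\section{Main results}\label{S3}

\begin{hypo}\label{hyp1}
The kernels $F^{(1)},F^{(2)},F^{(3)}_\pm$ are smooth and supported in $|p_1|,|p_2|,|k|\le\Lambda$.
\end{hypo}

\begin{theo}[Infinite-volume limit]\label{thm1}
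Assume Hypothesis \ref{hyp1}. For small $|g|$ there is a mass counterterm $\delta=\delta_g$, independent of $f$, with $\|\delta_g\|_\cM\le Cg^2$ and the following properties.
\begin{itemize}
\item[(i)] $H_f$ has a unique ground state $\Omega_f$, of energy $E_f$, with a gap at least $m/2$.
\item[(ii)] There are an automorphism $\pi$ of $\gA$ and a self-adjoint operator $H\ge0$ on $\cH$, both commuting with translations, such that $H\Omega=0$ and
\begin{multline*}
\lim_{f\to1}\la\Omega_f,A_0e^{-it_1(H_f-E_f)}A_1\cdots e^{-it_n(H_f-E_f)}A_n\Omega_f\ra\\
=\la\Omega,\pi(A_0)e^{-it_1H}\pi(A_1)\cdots e^{-it_nH}\pi(A_n)\Omega\ra
\end{multline*}
for all $A_l\in\gA$ and $t_l\in\R$. For local $A$ we have $\|\pi(A)-A\|=O(g)$.
\item[(iii)] $H\iota u=\iota\omega u$ for every soft $u\in\h_D$.
\end{itemize}
\end{theo}

\begin{rema}
By (ii), $(\cH,\pi,\Omega)$ is the GNS representation of the infinite-volume vacuum, and $H$ is its Hamiltonian. In this representation the bare observables are the $\pi(A)$, whereas $b$, $a$ and $N_Z$ refer to dressed particles. Statement (iii) is the usual renormalization condition: the physical electron has the relativistic dispersion relation, with mass $m$.
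\end{rema}

The decay rate given by Fermi's golden rule is the nonnegative $3\times3$ matrix
\[
\Gamma_Z(k)_{\lambda\lambda'}=2\pi\sum_{s_1,s_2}\int\overline{F^{(1)}_\lambda}F^{(1)}_{\lambda'}\;\delta\big(\omega(p)+\omega(k-p)-\omega_3(k)\big)\dd p,
\]
where $F^{(1)}_\lambda=F^{(1)}((p,s_1),(k-p,s_2),(k,\lambda))$ and $\delta(\cdot)$ is the Dirac measure.

\begin{hypo}\label{hyp2}
We have $0<M<\Lambda$, and $\Gamma_Z(k)$ is positive definite whenever $\omega_3(k)\le M$.
\end{hypo}

For every $M$, the physical kernels satisfy Hypothesis \ref{hyp2} as soon as their cutoff function has no zero in $|p|\le M$ (Appendix \ref{appA}). Let
\[
\cE=\Ran\1(H\le M),\qquad \cE_D=\Ran\1(H_0\le M)\1(N_Z=0).
\]
Thus $\cE_D$ is the space of states of the free Dirac field with energy at most $M$.

\begin{theo}[Asymptotic completeness]\label{thm2}
Assume Hypotheses \ref{hyp1} and \ref{hyp2}. There is $g_M>0$ such that, for $0<|g|\le g_M$, the wave operators
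\[
\Omega^\pm=\operatorname*{s-lim}_{t\to\pm\infty}e^{itH}e^{-itH_0}\big|_{\cE_D}
\]
exist and are unitary from $\cE_D$ onto $\cE$. Consequently:
\begin{itemize}
\item[(i)] the scattering operator $(\Omega^+)^*\Omega^-$ is unitary on $\cE_D$;
\item[(ii)] the pair $(H,P)$ on $\cE$ is unitarily equivalent to the energy and momentum of the free Dirac field on $\cE_D$. In particular, the spectrum of $H$ in $(0,M]$ is purely absolutely continuous, and below $M$ there is no mass shell other than that of the electron and the positron.
\end{itemize}
\end{theo}

\begin{theo}[Decay of the boson]\label{thm3}
Under the assumptions of Theorem \ref{thm2}, the following holds with constants independent of $g$.
\begin{itemize}
\item[(i)] For all $\psi\in\cE$, $\|N_Z^{1/2}e^{-itH}\psi\|\to0$ as $|t|\to\infty$, and
\[
\int_\R\|N_Z^{1/2}e^{-itH}\psi\|^2\dd t\le Cg^{-2}\|\psi\|^2 .
\]
\item[(ii)] Let $M_0<M$. There is a Hermitian matrix $\Delta_g(k)$, bounded uniformly in $k$ and $g$, such that for all unit vectors $\zeta,\zeta'\in\h_Z$ supported in $\omega_3\le M_0$,
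\[
\sup_{t\ge0}\Big|\la\iota\zeta',e^{-itH}\iota\zeta\ra-\la\zeta',e^{-it(\omega_3+g^2\Delta_g-\frac i2g^2\Gamma_Z)}\zeta\ra\Big|\le C|g|^{1/7}.
\]
\end{itemize}
\end{theo}

\begin{rema}
1) The operators $b^*(u)$ belong to $\pi(\gA)$, are translation covariant, and for soft $u$ create exact one-particle states from the vacuum. So $\Omega^\pm$ produce the Haag--Ruelle scattering states of electrons and positrons.

2) The conclusion of Theorem \ref{thm2} is false at $g=0$ if $M>m_Z$. A condition like Hypothesis \ref{hyp2} is also necessary, because a boson with momentum beyond the cutoff is stable.

3) We do not remove the ultraviolet cutoff. Our $g_M$ depends on $M$ and on the kernels.
\end{rema}

Theorem \ref{thm1} is proven in Section \ref{S4} by a convergent dressing transformation. The idea of dressing goes back to \cite{GS}. For the vacuum we use the Kirkwood--Thomas ansatz \cite{KT,DK} in the form given by Yarotsky \cite{Ya}. We then transport the vacuum and the one-particle states by quasi-local flows, in the spirit of \cite{HW,BMNS}. The generators are built here by a different method, because the boson field is unbounded.

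Theorems \ref{thm2} and \ref{thm3} are proven in Section \ref{S5}. The framework is Kato smoothness \cite{Kato,IO}, with dispersive estimates applied to commutators as in \cite{BM}. The main point is to study the pair amplitude $cc\,e^{-itH}\psi$ while letting the \emph{full} dynamics act on the other particles. This removes all disconnected terms, which are not small on the time scale $g^{-2}$. What remains is a closed system of inequalities for the number of collisions and the number of decays, and the golden rule makes it coercive.

Appendix \ref{appA} verifies the hypotheses for the physical kernels. Appendix \ref{appB} contains the terminology and the elementary estimates on local operators used throughout.

\section{Removal of the spatial cutoff}\label{S4}

We divide space into the cells $L(y+[0,1)^3)$, $y\in\Z^3$, where $L$ is large and will be fixed below. Several norms will depend on a parameter $\kappa\ge1$. We call a family \emph{analytic} if, for every $\kappa$, it is a power series in the real variables $(g,\delta)$ with a majorant that converges for small $|g|+\|\delta\|_\cM$. The majorant must not depend on the cutoff $f$ or on the flow parameter $s\in[0,1]$. The symbol $O(g^l)$ means that this series starts at order $l$ in $g$. Only finitely many values of $\kappa$ are needed in the end, so fixed losses in $\kappa$ are harmless.

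\subsection{An auxiliary lattice system}

The operator $H_0$ is not a small perturbation of an operator acting cell by cell. It becomes one after decoupled modes are added.

Choose a real $j\in C_0^\infty((-1,1)^3)$ such that the functions $j_y=j(\cdot/L-y)$ satisfy $\sum_yj_y^2=1$. Set
\[
\h^e=\bigoplus_{y\in\Z^3}\h,\qquad Ju=(j_yu)_y,\qquad h^\star=\bigoplus_yh,\qquad H^\star=\dG(h^\star).
\]
Then $J$ is an isometry and $H^\star\ge mN$ acts site by site. With $D=Jh-h^\star J$, define
\[
\gt=DJ^*+JD^*-JJ^*DJ^*+J\delta J^* .
\]
Since $J^*D$ is self-adjoint, so is $\gt$, and $(h^\star+\gt)J=J(h+\delta)$. The components of $D$ are the commutators $[j_y,h]$, and the kernel of $h$ is a Schwartz function plus a multiple of the Dirac measure. Hence
\begin{equation}\label{hop}
\sup_y\sum_{y'}d(\{y,y'\})^r\|\gt_{yy'}\|\le\varepsilon_0:=C(L^{-1}+\|\delta\|_\cM),
\end{equation}
with $C$ independent of $L\ge1$.

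Let $H^e_f=H^\star+\dG(\gt)+gH^e_I(f)$, where $J$ is applied to each leg of the interaction. This operator is the sum of $H_f$ and of a free Hamiltonian on the Fock space over $(\Ran J)^\perp$. The latter has a gap if $\varepsilon_0<m/2$.

Locality passes between the two lattices as follows.
\begin{itemize}
\item[(L1)] If $O$ is even and supported in the sites $X$, then $\Gamma(J)^*O\Gamma(J)$ is supported in the cells $X+\{-1,0\}^3$, and its norm $|\cdot|_{\kappa,0}$ is not larger. This follows from $\Gamma(J)c^\sharp(u)=c^\sharp(Ju)\Gamma(J)$ and $c\,\Gamma(J)^*=(J^*\otimes\Gamma(J)^*)c$.
\item[(L2)] If $O$ is supported in the cells $Y$, let $O^e$ be its copy on the Fock space over $J\1_Y\h$, extended by the identity. Then $O^e\Gamma(J)=\Gamma(J)O$, and $O^e$ is supported in the sites $Y+\{0,1\}^3$.
\end{itemize}

\subsection{The vacuum}

Let $Q_{2,2}=\1(N_D=2)\1(N_Z=2)$.

\begin{prop}\label{vac}
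Let $L$ be large. There is an analytic family $K_f(s)=O(g)$ of summable anti-self-adjoint interactions of order $0$ such that the solution of $\dot U_f=K_fU_f$, $U_f(0)=1$, satisfies
\begin{equation}\label{flat}
U_f(1)^*H_fU_f(1)=E_f+\dG(h+\delta)+W^\flat_f ,
\end{equation}
where $E_f\in\R$ and $W_f^\flat=O(g)$ is an analytic family of normal interactions of order $1/2$. Translating $f$ translates the operator $K_f$. The terms of $K_f$ and $W^\flat_f$ converge as $f\to1$. The limit $W^\flat$ satisfies
\begin{equation}\label{first}
\iota^*W^\flat\iota=O(g^2),\qquad (1-Q_{2,2})W^\flat\iota\zeta=gV\iota\zeta+O(g^2)\quad(\zeta\in\h_Z).
\end{equation}
\end{prop}

\begin{proof}
\textbf{Step 1: an eigenvector.} For a finitely supported $\bn=(n_y)\ne0$, let $\cH_\bn$ be the subspace with $n_y$ particles at each site $y$ of the auxiliary lattice. Write $|\bn|=\sum_yn_y$ and $\bn(Y)=\sum_{y\in Y}n_y$. For $v_\bn\in\cH_\bn$ with an even number of fermions, let $\hat v_\bn$ be the operator $|v_\bn\ra\la\Omega|$ on the Fock space of $\supp\bn$, extended by the identity. These operators commute, and the product of two of them vanishes if their supports meet.

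Write $H_f^e=H^\star+\sum\phi$. Each $\phi$ is either $\dG(\gt_{yy'})$ or a cubic term with its legs on prescribed sites. It is supported in a set $Y_\phi$ of at most three sites, changes $N$ by some $\nu_\phi$, and maps $\cH_\bn$ into a single $\cH_{\bn'}$ with norm at most $|\phi|(1+\bn(Y_\phi))$. By \eqref{hop} and Hypothesis \ref{hyp1}, the numbers $|\phi|$ can be chosen independent of $f$, with
\[
\sup_y\sum_{\phi:\,y\in Y_\phi}e^{\kappa\nu_\phi}d(Y_\phi)^r|\phi|\le\varepsilon_1:=C\varepsilon_0+C_{\kappa,L}|g| .
\]

We look for an eigenvector $\Psi=e^S\Omega$ with $S=\sum_\bn\hat v_\bn$. Since $[H^\star,\hat v_\bn]=(H^\star v_\bn)^\wedge$, the eigenvalue equation reads
\begin{equation}\label{KT}
v=-(H^\star)^{-1}\1(N\ge1)\sum_\phi e^{-S}\phi\,e^S\Omega .
\end{equation}
We use the norm
\[
\|v\|_\kappa=\sup_y\sum_{\bn:\,n_y>0}|\bn|\,e^{\kappa|\bn|}d(\supp\bn)^r\|v_\bn\| .
\]
Only the terms of $S$ that meet $Y_\phi$ contribute to $e^{-S}\phi e^S$, and any product of four of them vanishes. So the right side of \eqref{KT} is a polynomial of degree at most $6$ in $v$. A term of degree $l$, formed from $\phi$ and $v_{\bn_1},\dots,v_{\bn_l}$, lies in a single $\cH_{\bn'}$. Here $|\bn'|=\nu_\phi+\sum_i|\bn_i|$, and $\supp\bn'$ is contained in the union of $Y_\phi$ and the sets $\supp\bn_i$. Before $(H^\star)^{-1}$ is applied, its norm is at most $7|\phi|\prod_i\bn_i(Y_\phi)\|v_{\bn_i}\|$.

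The operator $(H^\star)^{-1}$ cancels the weight $|\bn'|$. If the site $y$ in the norm lies in $Y_\phi$, we sum over the $\bn_i$ and then over $\phi$. If it lies in $\supp\bn_1$, say, we sum over $\bn_2,\dots,\bn_l$, then over $\phi$, which gives $\varepsilon_1|\bn_1|$, and then over $\bn_1$. Thus each multilinear part has norm at most $C\varepsilon_1/m$, with $C$ absolute. The constant term is $O(g)$.

For large $L$, independent of $\kappa$, the contraction principle therefore gives an analytic solution $v=O(g)$. The same estimates with $\sup_y$ replaced by $\sum_y$ show that $v$ is summable for each $f$. Hence $S$ and $[N,S]$ are bounded, and $\Psi$ is an eigenvector. For fixed $f$ and very small $g$ it is the ground state of $H^e_f$, so it belongs to $\Ran\Gamma(J)$. By analyticity in $g$, this remains true in the whole range. At first order in $g$, the vector $v$ contains two fermions and one boson.

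\smallskip
\textbf{Step 2: a generator.} Replace $g$ by $sg$. Then $\dot\Psi=\dot S\Psi$. Let $S_y$ be the sum of the $\hat v_\bn$ with $n_y>0$. Since $S_y^2=0$, we have $\Psi=(1+S_y)e^{S-S_y}\Omega$, and therefore $(q_y-S_y)\Psi=0$.

Let $O$ be reduced on $X\neq\emptyset$, and let $y$ be the first site of $X$ in lexicographic order. Then $O=Oq_y+q_yOp_y$, that is,
\begin{equation}\label{KS}
O=O(q_y-S_y)+(q_y-S_y)^*Op_y+\big[OS_y+S_y^*Op_y\big].
\end{equation}
The first term annihilates $\Psi$, and so does the adjoint of the second. In the bracket, the contribution of $\hat v_\bn$ is still reduced at the sites of $X\setminus\supp\bn$. By Lemma \ref{B1}(i), it splits into reduced operators and a scalar at the cost of a factor $3^{|\bn|}$. Discarding the scalars, we obtain a linear map on reduced interactions. Its norm for $\|\cdot\|_{\kappa,0}$ is at most $C\|v\|_{2\kappa+3}$. Indeed, for given $X$ only sets $\supp\bn$ containing the one site $y$ occur, and for given $\bn$ there are at most $|\bn|$ choices of $y$. The same bound holds for the norm of summable interactions.

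Starting from the reduced interaction $\dot S$ and iterating \eqref{KS}, we get
\[
\dot S=\lambda_s+R'+R,\qquad R'\Psi=0,\qquad R^*\Psi=0,
\]
with $\lambda_s\in\C$ and $R=O(g)$ analytic and summable. Hence $K^e=R-R^*$ satisfies $K^e\Psi=\dot\Psi-\lambda_s\Psi$. At first order $R=\dot S$, because $\hat v_\bn q_y=0$ for $y\in\supp\bn$.

The compression $\Gamma(J)^*K^e\Gamma(J)$ satisfies the same equation with $\Gamma(J)^*\Psi$ in place of $\Psi$. It is an interaction by (L1). We repeat the construction with $j_y(\cdot-x_0)$ in place of $j_y$, and define $K_f$ as the average of the compressions over $x_0\in[0,L)^3$. The vector $\Gamma(J)^*\Psi$ does not depend on $x_0$, being the analytic continuation of the ground state of $H_f$ normalized by $\la\Omega,\cdot\ra=1$. So $U_f(1)\Omega$ is an eigenvector of $H_f$. The compression is periodic in $x_0$, so the average is covariant under all translations of $f$.

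\smallskip
\textbf{Step 3: the transformed Hamiltonian.} With $\alpha_s=U_f(s)^*\cdot U_f(s)$, we have
\[
\alpha_1(H_f)=\dG(h+\delta)+g\alpha_1(H_I(f))+\int_0^1\alpha_s\big([\dG(h+\delta),K_f(s)]\big)\dd s .
\]
By Lemma \ref{B2}, the last two terms form a summable interaction of order $1/2$. It has $\Omega$ as an eigenvector, so Lemma \ref{B1}(ii) gives \eqref{flat}.

All quantities above are absolutely convergent sums of multilinear expressions in the $\phi$, with majorants independent of $f$. Each $\phi$ converges as $f\to1$, so the terms converge by dominated convergence.

Finally, the first order part of $W^\flat$ consists of $V$, of the terms $F^{(3)}_\pm$, and of terms that change $(N_D,N_Z)$ by $\pm(2,1)$. This gives \eqref{first}.
\end{proof}

Put $H^\flat=\dG(h+\delta)+W^\flat$. By Lemma \ref{B1}(iii), the operators $\dG(h+\delta)+W^\flat_f$ and $H^\flat$ are self-adjoint on $\mathfrak D(N)$ and bounded below by $mN/2$. The former converge to $H^\flat$ on vectors with finitely many particles in a bounded region. These vectors form a core, so the convergence holds in the strong resolvent sense. The limit does not depend on how $f$ tends to $1$. Hence $H^\flat$ commutes with translations.

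\subsection{The one-particle states and the counterterm}

Let $\gT_\kappa$ be the Banach space of maps $T:\h\to\cH\ominus\C\Omega$ that commute with translations, preserve the fermionic parity, and have finite Hilbert--Schmidt sum
\[
\|T\|_\kappa=\sum_Xd(X\cup\{0\})^r\,\|e^{\kappa N}\Pi_X\Gamma(J)Tj_0\|_{\rm HS}.
\]
It contains $\iota\chi_l$. The following facts result from inserting $\sum_yj_y^2=1$ and using translation invariance. Each $T\in\gT_\kappa$ is bounded, by Schur's test. The operators $\iota^*T$ and $T^*T'$ are multipliers, and
\begin{equation}\label{alg}
\|T\mu\|_\kappa\le C\|T\|_\kappa\|\mu\|_\cM,\quad
\|\iota^*T\|_\cM\le C\|T\|_\kappa,\quad
\|T^*T'\|_\cM\le C\|T\|_\kappa\|T'\|_\kappa .
\end{equation}
For the last two we use $\|\mu\|_\cM\le C\sum_y\la y\ra^r\|j_y\mu j_0\|_{\rm HS}$, which is the Cauchy--Schwarz inequality.

\begin{lem}\label{res}
(i) $\|W^\flat T\|_\kappa\le C_\kappa|g|\,\|NT\|_\kappa$ and $\|\dG(\delta)T\|_\kappa\le C\|\delta\|_\cM\|NT\|_\kappa$.

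(ii) Let $\varpi\in C_0^\infty(\R^3;\R)$. Let $Q'$ be a spectral projection of $(N_D,N_Z)$ on whose range $H_0-\varpi(P)$ is bounded below by a positive constant. Then, for $L$ large independently of $\kappa$ and $\varpi$,
\[
\|N(H_0-\varpi(P))^{-1}Q'T\|_\kappa\le C\|T\|_\kappa .
\]
\end{lem}

\begin{proof}
Let $B=e^{\kappa N}\Pi_X\Gamma(J)Tj_0$. Since $N\ge|X|$ on $\Ran\Pi_X$,
\begin{equation}\label{sqrt}
\sum_{y\in X}\|N_y^{1/2}B\|_{\rm HS}\le|X|^{1/2}\|N^{1/2}B\|_{\rm HS}\le\|NB\|_{\rm HS}.
\end{equation}
Lift a term $W^\flat_Y$ by (L2), with support $Y'$. Being normal, it annihilates $B$ unless $Y'$ meets $X$. In that case it produces at most $2^{|Y'|}$ components $\Pi_{X'}$, all with $X'\subset X\cup Y'$. Each has weighted norm at most $C|W^\flat_Y|_{\kappa,1/2}\sum_{y\in X\cap Y'}\|N_y^{1/2}B\|_{\rm HS}$. Summing over $Y$ and using \eqref{sqrt} gives the first bound in (i).

Next consider $\dG(\gt)B$. Its component $\Pi_X$ is bounded by $\|\gt\|\,\|NB\|_{\rm HS}$. The term $\dG(\gt_{yy'})$ changes the occupied set only if $y$ is empty or $y'$ holds exactly one particle. On such states it is bounded by $C\|\gt_{yy'}\|(N_y+N_{y'})^{1/2}$, and it produces at most three components. By \eqref{hop} and \eqref{sqrt}, $\dG(\gt)$ is therefore bounded relative to $N$ in the norm $\|\cdot\|_\kappa$, with bound $C\varepsilon_0$ and $C$ absolute. The same argument applied to $J\delta J^*$ completes (i).

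For (ii), note that $\varpi(P)T=T\varpi(p)$. On $N\ge N_1$, we invert $T\mapsto(H^\star+\dG(\gt))T-T\varpi$, with $\delta=0$, by a Neumann series around $H^\star$. This is done in the space of lattice covariant maps into the auxiliary Fock space, with the same norm. The series converges when $C\varepsilon_0/m+C_L\|\varpi\|_\cM/(mN_1)<1$. For large $N_1$ the solution of this operator equation is unique, since the spectra of the two sides are separated. So it is the image under $\Gamma(J)$ of the map we want.

On each of the finitely many sectors with $N<N_1$, the operator $(H_0-\varpi(P))^{-1}Q'$ multiplies by a function of the momenta with bounded derivatives of all orders. Its blocks between tuples of sites then decay faster than any power of the distance. This proves (ii).
\end{proof}

\begin{prop}\label{one}
For small $g$ there are a counterterm $\delta_g=O(g^2)$ and a map $T=O(g)$ in $\gT_\kappa$, both analytic in $g$, with $T=T\chi_3$ and $\Ran T\subset\Ran\1(N\ge2)$, such that for soft $u\in\h_D$ and $\zeta\in\h_Z$,
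\begin{align}
H^\flat(\iota+T)u&=(\iota+T)\omega u,\label{eigD}\\
H^\flat(\iota+T)\zeta&=(\iota+T)\omega_3\zeta+gV\iota\zeta+O(g^2).\label{eigZ}
\end{align}
\end{prop}

\begin{proof}
Take $\varpi=\omega\chi_3$ and $Q'=\1(N\ge2)$. Lemma \ref{res}(ii) applies. Indeed, if $|P|\le4\Lambda$, then either some particle has momentum larger than $\Lambda_1$, and $H_0\ge\omega(P)+1$, or $H_0\ge(P^2+4m^2)^{1/2}$. By Lemma \ref{res}, the equation
\[
(H_0-\varpi(P))T_D+\dG(\delta)T_D+Q'W^\flat(\iota\chi_2+T_D)=0\qquad\text{on }\h_D
\]
has an analytic solution $T_D=O(g)$, given by a Neumann series. Set
\[
\Sigma=\iota^*W^\flat(\iota\chi_2+T_D)
=\Big(\iota^*W^\flat\iota-\iota^*W^\flat Q'\big(Q'H^\flat Q'-\varpi(P)\big)^{-1}Q'W^\flat\iota\Big)\chi_2 .
\]
This is a Hermitian multiplier on $\h_D$, supported in $|p|\le3\Lambda$. By \eqref{first} and \eqref{alg}, it is analytic in $(g,\delta)$ with values in $\cM$, and it is $O(g^2)$. So $\delta\mapsto-\Sigma(g,\delta)$ is a contraction for small $g$. Let $\delta_g$ be its fixed point. For soft $u$,
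\[
H^\flat(\iota+T_D)u=(\iota+T_D)\omega u+\iota(\delta+\Sigma)u ,
\]
which gives \eqref{eigD}.

On $\h_Z$ we set $T_Z=-(H_0-(\omega_3\chi_3)(P))^{-1}Q_{2,2}W^\flat\iota\chi_2$. Lemma \ref{res}(ii) applies for the same reason as before, now with two bosons present. Then \eqref{first} gives \eqref{eigZ}. Take $T=T_D\oplus T_Z$.
\end{proof}

\subsection{The normal form and the proof of Theorem \ref{thm1}}

From now on $\delta=\delta_g$.

\begin{prop}\label{normal}
There is a unitary $U$ on $\cH$, commuting with translations, such that $U\Omega=\Omega$, $U^*\gA U=\gA$, $U^*AU=A+O(g)$ for local $A$, and
\begin{equation}\label{NF}
H:=U^*H^\flat U=H_0+gV+gW_1+g^2W_2 .
\end{equation}
Here $W_1$ and $W_2$ are symmetric, translation invariant, normal interactions of order $1$, bounded uniformly in $g$. Both annihilate the soft one-fermion states, and $W_1$ also annihilates the soft one-boson states.
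\end{prop}

\begin{proof}
Define the isometries $I_s=(\iota+sT)A_s$, where $A_s=(1+s^2T^*T)^{-1/2}$. By \eqref{alg}, $I_s-\iota$ and $\dot I_s$ are $O(g)$ in $\gT_\kappa$. The multiplier $A_s$ preserves parity, so it commutes with $h$. Hence \eqref{eigD} and \eqref{eigZ} hold with $I_1$ in place of $\iota+T$.

We return to the physical cells. For parity preserving maps $\theta:\h\to\cH\ominus\C\Omega$ that commute with lattice translations, put
\[
\|\theta\|'_\kappa=\sum_Xd(X\cup\{0\})^r\|e^{\kappa N}\Pi_X\theta\1_0\| ,
\]
where $\1_y$ is the indicator of the cell $y$. A component $\Pi_X$ of the auxiliary lattice gives rise to at most $2^{8|X|}\le e^{6N}$ physical components. So $\|T\|'_\kappa\le C\|T\|_{\kappa+6}$ on $\gT_{\kappa+6}$.

Let $\theta_{X,y}$ be the operator $\Pi_X\theta\1_y\iota^*$ on the Fock space of the cells $X\cup\{y\}$, extended by the identity. Then $\gq(\theta)=\sum_{X,y}\theta_{X,y}$ is a normal interaction, with $\|\gq(\theta)\|_{\kappa,0}\le C\|\theta\|'_{2\kappa+2}$. It satisfies $\gq(\theta)\iota=\theta$ and $\gq(\theta)^*\iota=\iota\,\theta^*\iota$.

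On a state with occupied set $Y$, the operator $\theta_{X,y}$ vanishes unless $y\in Y$, and $\theta_{X,y}^*$ vanishes unless $X\subset Y$. Each produces a single occupied set. The sums over $(X,y)$ thus cost a factor $|Y|\le e^N$, and
\begin{equation}\label{qest}
\|\gq(\theta)T'\|'_\kappa+\|\gq(\theta)^*T'\|'_\kappa\le C\|\theta\|'_\kappa\|T'\|'_{\kappa+1}.
\end{equation}

Put $K=\gq(\theta)-\gq(\theta)^*$ and $\mathcal PT'=\1(N\ge2)T'+\frac14\iota(\iota^*T'-T'^*\iota)$. If $\iota^*\theta$ is anti-self-adjoint, then $\mathcal P(K\iota)=\theta$. By \eqref{qest}, the equation
\[
\theta+\mathcal P\big(K(I_s-\iota)\big)=\mathcal P\dot I_s
\]
has an analytic solution $\theta=O(g)$, and $\iota^*\theta$ is anti-self-adjoint. The equation then says that $KI_s-\dot I_s=\iota B$ with $B$ self-adjoint. But $I_s^*(KI_s-\dot I_s)=A_sB$ is anti-self-adjoint, so $A_sB+BA_s=0$. Since $A_s$ is strictly positive, $B=0$. Thus $KI_s=\dot I_s$. This identity persists when we average $K$ over the translations by $[0,L)^3$, which makes $K$ translation invariant.

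Let $U(s)$ be the propagator of the averaged $K$, given by Lemma \ref{B2}(iii), and let $U=U(1)$. By uniqueness, $U\iota=I_1$. By Lemma \ref{B2}, $H-H_0$ is a normal interaction of order $1$, analytic in $g$ and $O(g)$. Let $V+W_1$ be its first Taylor coefficient. This defines $W_1$ and $W_2$.

For soft $u\in\h_D$, \eqref{eigD} gives $(H-H_0)\iota u=0$ for all small $g$, and $V\iota u=0$. So $W_1\iota u=W_2\iota u=0$. For soft $\zeta\in\h_Z$, \eqref{eigZ} gives $(H-H_0)\iota\zeta=gU^*V\iota\zeta+O(g^2)$. So $W_1\iota\zeta=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Part (i) follows from \eqref{flat} and the lower bound $mN/2$. In particular $\Omega_f=U_f(1)\Omega$. By Lemma \ref{B2} and the termwise convergence of $K_f$, both $U_f(1)^*AU_f(1)$ and $U_f(1)AU_f(1)^*$ converge in norm for $A\in\gA$. So the first limit defines an automorphism $\alpha$. It commutes with translations, for the same reason as $H^\flat$. Set $\pi(A)=U^*\alpha(A)U$. Part (ii) follows from the strong resolvent convergence to $H^\flat$, and (iii) from Proposition \ref{normal}.
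\end{proof}

\section{Proofs of Theorems \ref{thm2} and \ref{thm3}}\label{S5}

We work with the normal form \eqref{NF}, and write $W=gW_1+g^2W_2$ and $H'=gV+W$. We take $g>0$ and $t\ge0$; the other signs are treated in the same way. Constants implied by $\lesssim$ do not depend on $g$.

By continuity there is $M'\in(M,\Lambda)$ such that $\Gamma_Z(k)\ge\gamma_0>0$ for $\omega_3(k)\le M'$. Let
\[
Q=\1(H_0>M'),\qquad \cL=\Ran(1-Q).
\]
States in $\cL$ contain at most $M'/m$ particles, all with momenta smaller than $\Lambda$. Annihilation operators preserve $\cL$. By Lemma \ref{B1}(iii) and a Neumann series, $\|N^l\psi\|\lesssim\|H^l\psi\|$ for $1\le l\le6$. This justifies all the manipulations below on vectors of $\cE$.

\subsection{Estimates on the dressed interaction}

Let $\beta=\chi_1(p)c$, written $\beta(x)$ in position space. Let $w=\la x_1-x_2\ra^{-2}$ act on $\h\otimes\h$. We measure the presence of two nearby particles, or of high free energy, by
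\[
\cD(\psi)=\|w\beta\beta\psi\|+\|N^4Q\psi\| .
\]
For $\epsilon\in\{0,1\}$ we also put
\[
D_\epsilon(\psi)=\inf\big\{\|w\beta\beta\varphi\|+\epsilon\|a\varphi\|+\|N^3\psi'\|:\ \psi=\varphi+\psi',\ \varphi\in\cL\big\}.
\]
Let $\beta_\tau=e^{-i\tau h}\beta$. Splitting $\psi=(1-Q)\psi+Q\psi$ and using $\int\|\beta_\tau(x)\psi\|^2\dd x\le\la\psi,N\psi\ra$, we find, uniformly in $\tau$,
\begin{equation}\label{her}
D_\epsilon(\psi)+\Big(\int D_\epsilon(\beta_\tau(x)\psi)^2\dd x\Big)^{1/2}\lesssim\cD(\psi)+\epsilon\|a\psi\| .
\end{equation}

\begin{lem}\label{ideal}
Let $B$ be an even or odd normal interaction with $\|B\|_{2,2}\le1$ that annihilates the soft one-fermion states. Put $\epsilon=0$ if $B$ also annihilates the soft one-boson states, and $\epsilon=1$ otherwise.
\begin{itemize}
\item[(i)] For $\varphi\in\cL$ we have $\|N^3B\varphi\|\lesssim\|w\beta\beta\varphi\|+\epsilon\|a\varphi\|$. For all $\psi$,
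\[
\|B\psi\|+\|[c,B]\psi\|+\|w^{-1}[\beta,[\beta,B]]\psi\|\lesssim D_\epsilon(\psi).
\]
\item[(ii)] If $B^*$ annihilates the same states, then
\[
|\la\psi_1,B\psi_2\ra|\lesssim\big(\cD(\psi_1)+\epsilon\|a\psi_1\|\big)\big(\cD(\psi_2)+\epsilon\|a\psi_2\|\big).
\]
If moreover $\iota^*B\iota=0$, the term $\|a\psi_1\|\|a\psi_2\|$ can be omitted.
\end{itemize}
\end{lem}

\begin{proof}
Write $|B_X|=|B_X|_{2,2}$. On states with $N\le M'/m$, expand $B_X$ in Wick monomials with $l$ creation and $l'\le M'/m$ annihilation operators. The kernels are determined by induction on $l'$. They are supported in $X$ and have norm $\lesssim|B_X|e^{-l}$. Normality excludes $l=0$ and $l'=0$.

Summed over $X$, the monomials with $l'=1$ have kernel $B\iota$. So those that annihilate a single fermion add up to zero on $\cL$. If $\epsilon=0$, the same holds for a single boson. Let $B'_X$ be what remains of $B_X$ after these monomials are deleted. Let $\Pi'_X$ project onto the states that have at least two particles in $X$ or, if $\epsilon=1$, a boson in $X$. Then $B=\sum_XB'_X$ on $\cL$, and for $\varphi\in\cL$,
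\[
B'_X=q_XB_X'\Pi'_X,\qquad\|(N+1)^4B'_X\varphi\|\lesssim|B_X|\,\|\Pi'_X\varphi\| .
\]
Suppose that $\mu_X\ge0$ and $\sup_y\sum_{X\ni y}d(X)^4\mu_X\lesssim1$. Then $\sum_X\mu_XN_X(N_X-1)$ is a pair potential bounded by $Cw^2$, and $c=\beta$ on $\cL$. Therefore
\begin{equation}\label{count}
\sum_X\mu_X\|\Pi'_X\varphi\|^2\lesssim\|w\beta\beta\varphi\|^2+\epsilon\|a\varphi\|^2 .
\end{equation}
The bound on $N^3B\varphi$ follows by duality from \eqref{count}, the Cauchy--Schwarz inequality and $\sum_X|B_X|q_X\lesssim N$.

Since annihilation operators preserve $\cL$, we may also replace $B$ by $\sum_XB'_X$ in the commutators acting on $\varphi$. These commutators vanish on $\ker\Pi'_X$, which is invariant under annihilation. The vector $[c,B'_X]\varphi$ is supported in the cells $X$ in its first variable, and has norm $\lesssim|B_X|\|\Pi'_X\varphi\|$. With $k_X(x)=\sum_{y\in X}\la x-Ly\ra^{-8}$, we also have
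\[
\la x_1-x_2\ra^2\|[\beta(x_1),[\beta(x_2),B'_X]]\varphi\|\lesssim d(X)^2k_X(x_1)k_X(x_2)|B_X|\,\|\Pi'_X\varphi\| .
\]
Schur's test and \eqref{count}, with $\mu_X=d(X)^2|X|^2|B_X|$, give both commutator bounds for $\varphi$. For a general vector $\psi'$, the same inequalities hold with $B_X$ in place of $B'_X$ and $N_X^3\psi'$ in place of $\Pi'_X\varphi$, and $\sum_X\mu_XN_X^6\lesssim N^6$. With Lemma \ref{B1}(iii), this proves (i).

In (ii), the terms containing $Q\psi_1$ or $Q\psi_2$ are bounded by (i), applied to $B$ or $B^*$. Between two vectors of $\cL$ we may also delete the monomials that create a single fermion, or a single boson if $\epsilon=0$. We then apply \eqref{count} on both sides. If $\iota^*B\iota=0$, the monomials with $l=l'=1$ can be deleted too. Every remaining monomial then has at least two legs on one side.
\end{proof}

The lemma applies, after normalization, to $W_1$ with $\epsilon=0$, and to $V$ and $W_2$ with $\epsilon=1$.

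\subsection{The propagation estimate for pairs}

Let $h^{(2)}=h\otimes1+1\otimes h$ and $\chi^{(2)}=\chi_2\otimes\chi_2$. The Hessians of $\omega$ and $\omega_3$ are positive definite for $|p|\le3\Lambda$, and $\la x\ra^{-2}\in L^2(\R^3)$. The stationary phase method, applied at fixed total momentum for the second bound, gives
\begin{equation}\label{disp}
\|e^{i\tau h}\check\chi_1\|_\infty\lesssim\la\tau\ra^{-3/2},\qquad\|we^{-i\tau h^{(2)}}\chi^{(2)}w\|\lesssim\la\tau\ra^{-3/2}.
\end{equation}
The second bound also holds with $\chi^{(2)}$ squared. By the $TT^*$ argument, and because $h$ has bounded derivatives,
\begin{equation}\label{smooth}
\int_\R\|we^{-i\tau h^{(2)}}\chi^{(2)}\Phi\|^2\dd\tau\lesssim\|\Phi\|^2,\qquad\|we^{-i\tau h^{(2)}}w^{-1}\|\lesssim\la\tau\ra^2 .
\end{equation}

Fix a finite time $t_*$; no constant will depend on it. For $\psi\in\cE$ put $\psi_t=e^{-itH}\psi$. For an operator $O$, let $\sm O$ be the supremum of $\|O\psi_t\|_{L^2(0,t_*)}$ over the unit vectors $\psi\in\cE$. Define the finite numbers
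\[
\sX=g\sm a,\qquad\sY=\sm{w\beta\beta}+\sm{N^4Q}.
\]
The quantity $\sX^2$ counts decays, and $\sY^2$ counts collisions.

The pair amplitude $\Phi_t=\beta\beta\psi_t$ takes values in $\h\otimes\h\otimes\cH$. It satisfies $\chi^{(2)}\Phi_t=\Phi_t$ and
\begin{equation}\label{pair}
i\partial_t\Phi_t=(h^{(2)}+H)\Phi_t+S_0+S_1+S_2,
\end{equation}
where $H$ acts on the third factor and
\begin{gather*}
S_0=[\beta(x_1),[\beta(x_2),H']]\psi_t,\\
S_1=[\beta(x_1),H']\beta(x_2)\psi_t,\qquad S_2=\pm[\beta(x_2),H']\beta(x_1)\psi_t .
\end{gather*}
The group $e^{-i\tau H}$ is unitary and commutes with $w$ and $h^{(2)}$. It therefore plays no role when we estimate $w\Phi_t$ by Duhamel's formula. We write $S_l=S_l^V+S_l^W$ according to $H'=gV+W$, and abbreviate $\cD_t=\cD(\psi_t)$. By symmetry, it suffices to discuss $S_0$ and $S_1$.

\begin{lem}\label{sources}
Let $S$ be $S_0$, or a component of $S_1$ in which particle $1$ is a fermion. Then
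\begin{align}
\|we^{-i\tau h^{(2)}}S^V\|&\lesssim\la\tau\ra^{-3/2}\,g(\cD_t+\|a\psi_t\|),\label{SV}\\
\|we^{-i\tau h^{(2)}}S^W\|&\lesssim\la\tau\ra^{-3/2}\,g(\cD_t+g\|a\psi_t\|).\label{SW}
\end{align}
In the second case we also have
\begin{equation}\label{SV2}
\|we^{-i\tau h^{(2)}}S_1^V\|\lesssim\la\tau\ra^2g\,\cD_t .
\end{equation}
If particle $1$ is a boson, then $\|S_1\|\lesssim g(\cD_t+g\|a\psi_t\|)$. The same bound holds for $\|[a,H']\psi_t\|$.
\end{lem}

\begin{proof}
For $S_0$, combine Lemma \ref{ideal}(i) with the second bound in \eqref{disp}.

Let particle $1$ be a fermion. The value of $e^{-i\tau h^{(2)}}S_1$ at $(x_1,x_2)$ is
\[
[b(u),H']\,\beta_\tau(x_2)\psi_t,\qquad u=e^{i\tau\omega}\check\chi_1(\cdot-x_1),
\]
where spin indices are omitted. Let $B$ be one of $V,W_1,W_2$. The function $u$ is soft, so $B\iota u=0$. Hence $[b(u),B]$ and its adjoint both annihilate $\Omega$. This commutator also annihilates every soft one-particle state that $B$ annihilates. Its terms are $[b(\1_Xu),B_X]$, and $\|\1_Xu\|\lesssim|X|^{1/2}\|u\|_\infty$. By Lemma \ref{B1}(ii) and \eqref{disp}, it is a normal interaction of order $3/2$ with norm $\lesssim\la\tau\ra^{-3/2}$, uniformly in $x_1$. Lemma \ref{ideal}(i) gives
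\[
\|[b(u),B]\beta_\tau(x_2)\psi_t\|\lesssim\la\tau\ra^{-3/2}D_\epsilon(\beta_\tau(x_2)\psi_t).
\]
Square this, multiply by $w^2$, integrate over $x_1$ and then over $x_2$, and use \eqref{her}. This proves \eqref{SV} and \eqref{SW}.

Only $V_+$ contributes to $[\beta(x_1),V]$ when particle $1$ is a fermion. This commutator has the form $\int b^*(u_{x_1,x})\beta_Z(x)\dd x$, where $\beta_Z=\chi_1a$ and $\|u_{x_1,x}\|$ decays rapidly in $x_1-x$. So $\|wS_1^V\|\lesssim g\|w\beta\beta\psi_t\|$, and \eqref{SV2} follows from \eqref{smooth}.

Finally, $[a,V]=\bF^*b_-b_+$, and $\bF^*w^{-1}$ is bounded. Together with Lemma \ref{ideal}(i) and \eqref{her}, this gives the last two bounds.
\end{proof}

\begin{prop}\label{YX}
For small $g$, $\sY\lesssim1+\sX$.
\end{prop}

\begin{proof}
On $\cE$ we have
\[
N^4Q=H_0^{-1}N^4QH-H_0^{-1}N^4QH' .
\]
Here $\|H_0^{-1}Q\|\le1/M'$, $\|H_0^{-1}NQ\|\le1/m$, and $\sm{N^4QH}\le M\sm{N^4Q}$. Apply Lemma \ref{ideal}(i) to $(1-Q)\psi_t$ and Lemma \ref{B1}(iii) to $Q\psi_t$. This gives $\|N^3H'\psi_t\|\lesssim g(\cD_t+\|a\psi_t\|)$. Since $M<M'$, we conclude that
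\begin{equation}\label{high}
\sm{N^4Q}\lesssim\sX+g\sY .
\end{equation}

Consider the components of $\Phi_t$ with two fermions. Duhamel's formula for \eqref{pair}, together with \eqref{smooth}, \eqref{SV}, \eqref{SW} and Young's inequality, bounds the $L^2(0,t_*)$ norm of $w\Phi_t$ by $C(1+\sX+g\sY)$.

Let $\Phi^Z_t$ collect the components with at least one boson. We subtract $i\eta\Phi_t^Z$ from the generator, where $\eta>0$, and add it to the source. The initial term, and the sources covered by \eqref{SV} and \eqref{SW}, are bounded as before. For any other source $S'=\chi^{(2)}S'$, the Cauchy--Schwarz inequality in $s$ and \eqref{smooth} give
\[
\Big\|w\int_0^te^{-(t-s)(\eta+ih^{(2)}+iH)}S'_s\dd s\Big\|_{L^2(0,t_*)}\lesssim\eta^{-1/2}\|S'\|_{L^2(0,t_*)}.
\]
The remaining parts of $S_1$ and $S_2$ have $L^2$ norm $\lesssim g(\sX+\sY)$, by Lemma \ref{sources}. Also $\|\Phi^Z_t\|\lesssim\|a\psi_t\|+\cD_t$. With \eqref{high} we obtain
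\[
\sY\lesssim1+\sX+g\sY+\eta^{-1/2}g(\sX+\sY)+\eta^{1/2}(g^{-1}\sX+\sY).
\]
Choose $\eta=R^2g^2$ with $R$ large and fixed, and then $g$ small. The terms in $\sY$ are absorbed by the left side.
\end{proof}

\subsection{The golden rule estimate}

Define
\[
\gamma(\tau)=\bF^*e^{-i\tau h^{(2)}}\bF e^{i\tau\omega_3},\qquad\gamma=\int_0^\infty\gamma(\tau)\dd\tau .
\]
These are multipliers on $\h_Z$. By \eqref{disp}, $\|\gamma(\tau)\|\lesssim\la\tau\ra^{-3/2}$. Moreover $\gamma+\gamma^*=\Gamma_Z$. For a unit vector $\psi\in\cE$, put
\[
A_t=a\psi_t,\qquad G_t=\bF^*b_-b_+\psi_t .
\]

\begin{lem}\label{markov}
We have $G_t=G_t^{\rm in}-ig\gamma A_t+\rho_t$, where
\[
\|G^{\rm in}\|_{L^2(0,t_*)}\lesssim\|\beta\beta\psi\|,\qquad\|\rho\|_{L^2(0,t_*)}\lesssim g^{1/7}(1+\sX).
\]
\end{lem}

\begin{proof}
Apply $\bF^*=(\bF^*w^{-1})w$ to Duhamel's formula for the electron--positron component of \eqref{pair}. The initial term is $G^{\rm in}_t$, and it is bounded by \eqref{smooth}. All norms below are in $L^2(0,t_*)$, and we use Proposition \ref{YX} throughout.

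By \eqref{SW}, the sources $S_l^W$ contribute $\lesssim g(1+\sX)$. For $S_1^V$ and $S_2^V$, we use \eqref{SV2} when $\tau\le\tau_0$ and \eqref{SV} when $\tau>\tau_0$. Their contribution is
\[
\lesssim(g\tau_0^3+\tau_0^{-1/2})(1+\sX),
\]
and we choose $\tau_0=g^{-2/7}$.

The remaining source is $S_0^V=g\bF A_t$. It contributes
\[
-ig\int_0^\infty\gamma(\tau)\,\1(\tau\le t)\,e^{-i\tau(\omega_3+H)}A_{t-\tau}\dd\tau .
\]
Now $i\partial_tA_t=(\omega_3+H)A_t+[a,H']\psi_t$. By Lemma \ref{sources}, the last term has norm $\lesssim g(1+\sX)$. Also $\|A_t\|\lesssim1$ for each $t$, and $A$ has norm at most $\sX/g$. Hence
\[
g\,\big\|\1(\tau\le t)e^{-i\tau(\omega_3+H)}A_{t-\tau}-A_t\big\|_{L^2(0,t_*)}\lesssim(1+\sX)\min(1,g\la\tau\ra).
\]
Integration against $\la\tau\ra^{-3/2}$ gives an error $\lesssim g^{1/2}(1+\sX)$.
\end{proof}

\begin{prop}\label{main}
For small $g$, $\sX+\sY\lesssim1$. That is, for all $\psi\in\cE$,
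\begin{equation}\label{KS2}
\int_0^\infty\big(g^2\|a\psi_t\|^2+\cD(\psi_t)^2\big)\dd t\lesssim\|\psi\|^2 .
\end{equation}
\end{prop}

\begin{proof}
By Lemma \ref{markov}, the expected number of bosons satisfies
\begin{align*}
\frac{\rm d}{{\rm d}t}\|A_t\|^2&=2g\operatorname{Im}\la A_t,G_t\ra+\la\psi_t,i[W,N_Z]\psi_t\ra\\
&=-g^2\la A_t,\Gamma_ZA_t\ra+2g\operatorname{Im}\la A_t,G^{\rm in}_t+\rho_t\ra+\la\psi_t,i[W,N_Z]\psi_t\ra .
\end{align*}
Lemma \ref{ideal}(ii) applies to $[W_1,N_Z]$ with $\epsilon=0$. It applies to $[W_2,N_Z]$ with $\epsilon=1$, and $\iota^*[W_2,N_Z]\iota=0$ because $W_2$ is even. So the last term is $\lesssim g\cD_t^2+g^2\cD_t\|A_t\|$.

A state that contains a boson with $\omega_3>M'$ lies in $\Ran Q$. Since $\Gamma_Z\ge0$, it follows that
\[
\la A_t,\Gamma_ZA_t\ra\ge\gamma_0(\|A_t\|^2-\cD_t^2).
\]
Integrate over $(0,t_*)$, use $\|A_t\|\lesssim1$ and Proposition \ref{YX}, and take the supremum over $\psi$. We obtain
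\[
\gamma_0\sX^2\lesssim1+\sX+g^{1/7}(1+\sX)^2 .
\]
For small $g$ this bounds $\sX$, and hence $\sY$, independently of $t_*$ and $g$.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $\cL_D=\cL\cap\ker N_Z$. For $\varphi\in\cL_D$ put $\varphi^0_t=e^{-itH_0}\varphi$. Then $\cD(\varphi^0_t)=\|we^{-ith^{(2)}}\beta\beta\varphi\|$.

If $\varphi$ has smooth wave functions, then $w^{-1}\beta\beta\varphi$ is square integrable. Lemma \ref{ideal}(i) and \eqref{disp} give $\|H'\varphi^0_t\|=O(t^{-3/2})$. Such vectors are dense in $\cE_D$, so $\Omega^+$ exists by Cook's method. It is an isometry and intertwines $(H_0,P)$ with $(H,P)$. In particular it maps $\cE_D$ into $\cE$.

Now let $\psi\in\cE$. By Lemma \ref{ideal}(ii) and \eqref{smooth}, for every unit vector $\varphi\in\cL_D$,
\begin{align*}
|\la\varphi,e^{it_2H_0}\psi_{t_2}-e^{it_1H_0}\psi_{t_1}\ra|
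&\le\int_{t_1}^{t_2}|\la\varphi^0_t,H'\psi_t\ra|\dd t\\
&\lesssim g\Big(\int_{t_1}^{t_2}(\cD_t+\|a\psi_t\|)^2\dd t\Big)^{1/2}.
\end{align*}
By \eqref{KS2}, the projection of $e^{itH_0}\psi_t$ onto $\cL_D$ converges in norm. The orthogonal component has norm at most $\|Q\psi_t\|+\|a\psi_t\|$. This function of $t$ is Lipschitz and square integrable, so it tends to zero.

Thus $e^{itH_0}e^{-itH}\psi$ converges to some $\varphi\in\cL_D$. By the intertwining property of such limits, $\varphi\in\cE_D$. Then $\psi=\Omega^+\varphi$, so $\Omega^+$ is onto $\cE$. The same holds for $\Omega^-$, and (i) and (ii) follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Part (i) is contained in \eqref{KS2} and in the preceding proof.

For (ii), let $R=\1(H>M)\,\iota\,\1(\omega_3\le M_0)$, an operator on $\h_Z$. Then $HR=R\omega_3+O(g)$, and $M\|R\|\le\|HR\|\le M_0\|R\|+Cg$. So $\|HR\|\lesssim g$. The vector $\psi=\1(H\le M)\iota\zeta$ therefore satisfies $\|(N+1)(\psi-\iota\zeta)\|\lesssim g$. In particular $\|\beta\beta\psi\|\lesssim g$.

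Let $z_t\in\h_Z$ be the one-boson component of $\psi_t$, restricted to $\omega_3\le M$. Let $\Sigma_Z$ be the restriction of $\iota^*W_2\iota$ to $\h_Z$. It is a bounded Hermitian multiplier. Let $\zeta''\in\h_Z$ be supported in $\omega_3\le M$. Then $W_1\iota\zeta''=0$ and $\cD(\iota\zeta'')=0$. Lemma \ref{ideal}(ii), applied to $W_2-\dG(\iota^*W_2\iota)$, gives
\[
|\la\iota\zeta'',W\psi_t\ra-g^2\la\zeta'',\Sigma_Zz_t\ra|\lesssim g^2\|\zeta''\|\,\cD_t .
\]
Also $\la\iota\zeta'',V\psi_t\ra=\la\zeta''\otimes\Omega,G_t\ra$. Lemma \ref{markov} and Proposition \ref{main} now yield
\[
i\partial_tz_t=(\omega_3+g^2\Sigma_Z-ig^2\gamma)z_t+\sigma_t,\qquad\|\sigma\|_{L^2(0,\infty)}\lesssim g^{8/7}.
\]
Write $\Sigma_Z-i\gamma=\Delta_g-\frac i2\Gamma_Z$ with $\Delta_g$ Hermitian. On $\omega_3\le M$, the semigroup of the homogeneous equation has norm at most $e^{-\gamma_0g^2t/2}$. By the Cauchy--Schwarz inequality, the source changes $z_t$ by at most $Cg^{-1}g^{8/7}$, uniformly in $t\ge0$. Since $z_0=\zeta+O(g)$ and $\psi=\iota\zeta+O(g)$, this proves (ii).
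\end{proof}

\appendix

\section{The physical kernels}\label{appA}

Smear each field with a function $\varrho\in C_0^\infty(\R^3)$ of the momentum, supported in $|p|\le\Lambda$. Up to a nonzero constant,
\[
F^{(1)}=\varrho(p_1)\varrho(p_2)\varrho(k)\,\frac{\bar u(\xi_1)\gamma^\mu(g_V'-\gamma_5)v(\xi_2)\,\varepsilon_\mu(\xi_3)}{(\omega(p_1)\omega(p_2)\omega_3(k))^{1/2}} ,
\]
and the other kernels have similar expressions. All particles are massive. So the spinors $u,v$ and the polarization vectors $\varepsilon$, obtained by boosts from the rest frame, are smooth functions of the momentum. Hence Hypothesis \ref{hyp1} holds.

Suppose that $\varrho$ has no zero in $|p|\le M$, and let $\omega_3(k)\le M$. All three momenta on the energy shell then lie in that ball. So $\Gamma_Z(k)$ is positive definite unless, for some nonzero polarization $\varepsilon$, the function
\[
\sum_{s_1,s_2}|\bar u\gamma^\mu(g_V'-\gamma_5)v\,\varepsilon_\mu|^2
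\]
vanishes on the whole shell. This function is Lorentz invariant. In the rest frame of the boson, the standard trace formulas give its average over the shell as
\[
\tfrac43\big(g_V'^2(m_Z^2+2m^2)+m_Z^2-4m^2\big)|\varepsilon|^2>0 .
\]
Hence Hypothesis \ref{hyp2} holds.

\section{Local operators and interactions}\label{appB}

Let the one-particle space be a direct sum over $y\in\Z^3$. This covers both the physical cells and the auxiliary lattice. The Fock space is the graded tensor product of the Fock spaces of the sites. For a finite set $X$, we use the following notation:
\begin{itemize}
\item $N_X$ is the number of particles in $X$, $q_X=\1(N_X\ge1)$, and $p_X=1-q_X$;
\item $\Pi_X$ projects onto the states whose set of occupied sites is exactly $X$;
\item $d(X)=1+\operatorname{diam}X$, so that $d(X\cup Y)\le d(X)d(Y)$ if $X$ meets $Y$.
\end{itemize}

An operator of definite fermionic parity is \emph{supported} in $X$ if it acts on the factors in $X$ only. Let $O^\nu$ be the part of $O$ that changes $N$ by $\nu$. For $\sigma\ge1/2$ put
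\[
|O|_{\kappa,\sigma}=\sum_\nu e^{\kappa|\nu|}\|O^\nu(N+1)^{-\sigma}\| ,
\]
and for even $O$ put
\[
|O|_{\kappa,0}=\sum_\nu e^{\kappa|\nu|}\big(\|O^\nu\|+\|[c,O^\nu]\|+\|[c,(O^\nu)^*]\|\big).
\]
The last norm is submultiplicative.

An \emph{interaction of order} $\sigma$ is a family $B=(B_X)$, with $B_X$ supported in $X$, such that
\[
\|B\|_{\kappa,\sigma}=\sup_y\sum_{X\ni y}e^{\kappa|X|}d(X)^r|B_X|_{\kappa,\sigma}<\infty .
\]
It is even unless stated otherwise. It is \emph{summable} if this expression is finite with $\sum_y$ in place of $\sup_y$. It is \emph{normal} if $B_X\Omega=B_X^*\Omega=0$ for all $X$, that is, if $B_X=q_XB_Xq_X$. In both cases we identify $B$ with the operator $\sum_XB_X$. An operator supported in $X$ is \emph{reduced at} $y$ if $p_yOp_y=0$, and \emph{reduced on} $X$ if this holds for all $y\in X$.

\begin{lem}\label{B1}
\begin{itemize}
\item[(i)] Let $O$ be supported in $X$ and reduced at the sites of $X\setminus Y$. Then $O$ is a sum of operators supported in, and reduced on, subsets of $X$, the empty set corresponding to a scalar. Their norms add up to at most $3^{|Y|}|O|_{\kappa,\sigma}$.
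\item[(ii)] If $B$ is summable, $B\Omega=\lambda\Omega$ and $B^*\Omega=\bar\lambda\Omega$, then $B-\lambda$ can be written as a normal interaction of norm at most $\|B\|_{\kappa+2,\sigma}$.
\item[(iii)] If $B$ is normal and $\sigma\ge1$, then $\|N^lB\psi\|\le C_{l,\sigma}\|B\|_{1,\sigma}\|N^{l+\sigma}\psi\|$ for $l\ge0$.
\end{itemize}
\end{lem}

\begin{proof}
Let $\mathbb E_y$ be the partial expectation in the vacuum of the site $y$. These maps are commuting projections and are contractive for the norms above. Expanding $\prod_{y\in Y}(\mathbb E_y+(1-\mathbb E_y))O$ proves (i).

For (ii), reduce all terms by (i). If $B_X$ is reduced on $X$, then $B_X\Omega\in\Ran\Pi_X$. These spaces are mutually orthogonal, so $B_X\Omega=0$ for every $X\neq\emptyset$. The same holds for $B_X^*$.

For (iii), normality gives
\[
|\la\psi',B^\nu_X\psi\ra|\le C\la\nu\ra\|B_X^\nu(N+1)^{-\sigma}\|\,\|N_X^{1/2}\psi'\|\,\|N_X^{\sigma-1/2}\psi\| .
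\]
Sum over $X$ by the Cauchy--Schwarz inequality, apply the result on each sector of $N$, and sum over $\nu$.
\end{proof}

The next lemma is the usual estimate of multiple commutators in exponentially weighted norms; compare \cite{ADHH}.

\begin{lem}\label{B2}
Let $K(s)$, $0\le s\le1$, be anti-self-adjoint interactions of order $0$ on the physical cells, and let $\varepsilon=\sup_s\|K(s)\|_{\kappa+2,0}$ be small enough.
\begin{itemize}
\item[(i)] For an interaction $B$ of order $\sigma\le1$, the Dyson series
\[
\alpha_s(B)=\sum_{n\ge0}\int_{s\ge s_1\ge\dots\ge s_n\ge0}[\cdots[B,K(s_1)],\dots,K(s_n)]\dd s_1\cdots\dd s_n
\]
converges, and $\|\alpha_s(B)-B\|_{\kappa,\sigma}\le C\varepsilon\|B\|_{\kappa+1,\sigma}$. If $B$ and $K$ are both summable, or both normal, so is $\alpha_s(B)$. For a bounded local operator the series converges in norm, and it defines an automorphism of $\gA$.
\item[(ii)] For $\mu\in\cM$, $\|[\dG(\mu),K]\|_{\kappa,1/2}\le C\varepsilon\|\mu\|_\cM$.
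\item[(iii)] If $K$ is summable or normal, then $\dot U=KU$, $U(0)=1$, has a unique unitary solution preserving $\mathfrak D(N)$. It implements $\alpha_s=U(s)^*\cdot U(s)$.
\end{itemize}
\end{lem}

\begin{proof}
The commutator $[B_X,K_Y]$ vanishes unless $X$ meets $Y$, and its norm is at most $2|B_X|_{\kappa,\sigma}|K_Y|_{\kappa+1,0}$. Summing over $X$ and $Y$, each commutator with $K$ costs a factor $C\varepsilon$ and one power of $|X|$. In the term of order $n$, we pay for each power by lowering the exponent in $e^{\kappa|X|}$ by $1/n$. This term is then bounded by $(C\varepsilon n)^n/n!$, which is summable for small $\varepsilon$. The same proof works with operator norms, and for the inverse flow. This gives (i).

For (ii), decompose $\mu$ into the blocks $\mu_{yy'}=\1_y\mu\1_{y'}$, which satisfy $\sum_{y'}d(\{y,y'\})^r\|\mu_{yy'}\|\le C\|\mu\|_\cM$. The commutator
\[
[c^*\mu_{yy'}c,K_Y]=c^*\mu_{yy'}[c,K_Y]-[c,K_Y^*]^*\mu_{yy'}c
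\]
vanishes unless $y$ or $y'$ belongs to $Y$. Each term on the right contains only one unbounded factor, which is bounded by $(N+1)^{1/2}$.

Part (iii) is clear for summable $K$, since $K$ and $[N,K]$ are then bounded. For normal $K$, keep only the terms supported in a finite box. The resulting propagators fix $\Omega$. By (i), they and their adjoints converge on the dense set of vectors $A\Omega$ with $A$ local, so they converge strongly to unitaries. Lemma \ref{B1}(iii), applied to the commutators of $K$ with $N$, and Gronwall's inequality bound them uniformly on $\mathfrak D(N)$ and $\mathfrak D(N^2)$. We may therefore pass to the limit in the equation and in the formula for $\alpha_s$. Uniqueness follows from the antisymmetry of $K$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ADHH} D. Abanin, W. De Roeck, W. W. Ho, F. Huveneers, \textit{A rigorous theory of many-body prethermalization for periodically driven and closed quantum systems}, Comm. Math. Phys. \textbf{354} (2017), 809--827.

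\bibitem{AF} B. Alvarez, J. Faupin, \textit{Scattering theory for mathematical models of the weak interaction}, arXiv:1809.02456.

\bibitem{BDN} S. Bachmann, W. Dybalski, P. Naaijkens, \textit{Lieb--Robinson bounds, Arveson spectrum and Haag--Ruelle scattering theory for gapped quantum spin systems}, arXiv:1412.2970.

\bibitem{BMNS} S. Bachmann, S. Michalakis, B. Nachtergaele, R. Sims, \textit{Automorphic equivalence within gapped phases of quantum lattice systems}, Comm. Math. Phys. \textbf{309} (2012), 835--871.

\bibitem{BFG} J.-M. Barbaroux, J. Faupin, J.-C. Guillot, \textit{Spectral theory near thresholds for weak interactions with massive particles}, arXiv:1401.0649.

\bibitem{BFG2} J.-M. Barbaroux, J. Faupin, J.-C. Guillot, \textit{Local decay for weak interactions with massless particles}, arXiv:1611.07814.

\bibitem{BG} J.-M. Barbaroux, J.-C. Guillot, \textit{Spectral theory for a mathematical model of the weak interaction: the decay of the intermediate vector bosons $W^\pm$. I}, arXiv:0904.3171.

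\bibitem{BM} D. D. Botvich, V. A. Malyshev, \textit{Unitary equivalence of temperature dynamics for ideal and locally perturbed Fermi-gas}, Comm. Math. Phys. \textbf{91} (1983), 301--312.

\bibitem{CD} M. Combescure, F. Dunlop, \textit{Three-body asymptotic completeness for $P(\Phi)_2$ models}, Comm. Math. Phys. \textbf{85} (1982), 381--418.

\bibitem{DK} N. Datta, T. Kennedy, \textit{Expansions for one quasiparticle states in spin 1/2 systems}, arXiv:cond-mat/0104199.

\bibitem{DG} J. Derezi\'nski, C. G\'erard, \textit{Asymptotic completeness in quantum field theory. Massive Pauli--Fierz Hamiltonians}, Rev. Math. Phys. \textbf{11} (1999), 383--450.

\bibitem{FGS} J. Fr\"ohlich, M. Griesemer, B. Schlein, \textit{Asymptotic completeness for Compton scattering}, Comm. Math. Phys. \textbf{252} (2004), 415--476.

\bibitem{GMR} C. G\'erard, J. S. M{\o}ller, M. G. Rasmussen, \textit{Asymptotic completeness in quantum field theory: translation invariant Nelson type models restricted to the vacuum and one-particle sectors}, arXiv:1503.02166.

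\bibitem{GS} O. W. Greenberg, S. S. Schweber, \textit{Clothed particle operators in simple models of quantum field theory}, Nuovo Cimento \textbf{8} (1958), 378--406.

\bibitem{HW} M. B. Hastings, X.-G. Wen, \textit{Quasiadiabatic continuation of quantum states: the stability of topological ground-state degeneracy and emergent gauge invariance}, Phys. Rev. B \textbf{72} (2005), 045141.

\bibitem{IO} R. J. Iorio, M. O'Carroll, \textit{Asymptotic completeness for multi-particle Schroedinger Hamiltonians with weak potentials}, Comm. Math. Phys. \textbf{27} (1972), 137--145.

\bibitem{Kato} T. Kato, \textit{Wave operators and similarity for some non-selfadjoint operators}, Math. Ann. \textbf{162} (1966), 258--279.

\bibitem{KT} J. R. Kirkwood, L. E. Thomas, \textit{Expansions and phase transitions for the ground state of quantum Ising lattice systems}, Comm. Math. Phys. \textbf{88} (1983), 569--580.

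\bibitem{Le} G. Lechner, \textit{Construction of quantum field theories with factorizing S-matrices}, Comm. Math. Phys. \textbf{277} (2008), 821--860.

\bibitem{SZ} T. Spencer, F. Zirilli, \textit{Scattering states and bound states in $\lambda P(\phi)_2$}, Comm. Math. Phys. \textbf{49} (1976), 1--16.

\bibitem{Ve} M. Veltman, \textit{Unitarity and causality in a renormalizable field theory with unstable particles}, Physica \textbf{29} (1963), 186--207.

\bibitem{Ya} D. A. Yarotsky, \textit{Quasi-particles in weak perturbations of non-interacting quantum lattice systems}, arXiv:math-ph/0411042.

\end{thebibliography}

\end{document}
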